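\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{LM}{Energy-capacity inequality}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Alfv\'en's theorem for continuous weak solutions]{Alfv\'en's theorem, continuous weak solutions and obstructions to relaxation in ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q35, 76W05, 76B03, 53D05}
\keywords{Magnetohydrodynamics, weak solutions, magnetic reconnection, Taylor relaxation, symplectic rigidity}

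\begin{abstract}
We prove that magnetic field lines are frozen in for every continuous weak solution of ideal MHD whose magnetic field does not vanish. No H\"older exponent is required, so the result covers the range in which energy and cross helicity need not be conserved. Such solutions preserve field line connectivity and infinitely many quantities besides magnetic helicity, and there are smooth data from which they cannot relax to a Taylor state. For the resistive induction equation, uniform $C^{1/3}$ bounds prevent the shear of a guide field from decaying before the Sweet--Parker time. The frozen-in property fails for bounded solutions of the induction equation. The proofs rest on the energy-capacity inequality of symplectic topology.
\end{abstract}

\maketitle

\section{Introduction}

We study the equations of ideal magnetohydrodynamics (MHD) on $\T^3=(\R/2\pi\Z)^3$,
\begin{equation}\label{e:MHD}
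\begin{split}
\partial_t u+\Div(u\otimes u-B\otimes B)+\nabla p&=0,\\
\partial_t B+\curl(B\times u)&=0,\\
\Div u=\Div B&=0 .
\end{split}
\end{equation}
The relaxation theory of Woltjer \cite{W58} and Taylor \cite{T74} makes two claims about a turbulent plasma of very high conductivity. The first is that magnetic helicity survives. The second is that reconnection destroys every other topological constraint. For weak solutions of \eqref{e:MHD} the first claim is by now well understood. This paper concerns the second, and shows that it fails for continuous solutions whose magnetic field has no zeros, however rough they are.

\subsection{Weak solutions}

In terms of the electric field $E=B\times u$, the magnetic part of \eqref{e:MHD} reads
\begin{equation}\label{e:Faraday}
\partial_tB+\curl E=0,\qquad \Div B=0,
\end{equation}
and it entails
\begin{equation}\label{e:EB}
B\cdot E=0 .
\end{equation}
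Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS21,FLS24} identified \eqref{e:Faraday}--\eqref{e:EB} as a relaxation of the induction equation which retains helicity conservation while leaving room for reconnection. They raised the question of what else persists at this level, and of when Taylor's theory is valid. Our results for the ideal system use only \eqref{e:Faraday} and \eqref{e:EB}, understood in the sense of distributions. In particular they hold for compressible MHD as well.

\subsection{Conserved quantities}

Smooth solutions conserve energy, cross helicity and, for $B$ of mean zero, the magnetic helicity
\[
\mathcal H(B)=\int_{\T^3}\curl^{-1}B\cdot B\,dx .
\]
Energy and cross helicity are conserved in $C^\alpha$ for $\alpha>1/3$ \cite{CKS}. Magnetic helicity is conserved in $L^3$ \cite{KL} and in ideal limits of Leray--Hopf solutions \cite{FL}. It need not be conserved in the energy class \cite{BBV}, or even in $L^\infty_tL^{3,\infty}_x$ \cite{FLS24}.

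Dissipative solutions with non-zero helicity were constructed in $L^\infty$ in \cite{FLS24}, and in a H\"older class in \cite{EPP}. Giardi and Sz\'ekelyhidi \cite{GS} have now obtained solutions in $C^\alpha$, for every $\alpha<1/3$, which conserve neither energy nor cross helicity. Their magnetic fields are nowhere zero. So the class of continuous solutions without null points contains turbulent solutions up to the Onsager exponent. As far as we know, helicity was the only topological invariant known to be conserved throughout this class.

\subsection{Frozen field lines, reconnection and Taylor relaxation}

For smooth solutions, two fluid particles on a common field line remain on a common field line, and the flux through a material loop is constant \cite{Alf,New}. Hence the helicity of every magnetically closed subvolume is conserved \cite{Mof}. The non-smooth versions of these facts known to us, and of the underlying theorem on commuting flows, assume enough regularity for a flow to be defined: Lipschitz, log-Lipschitz or Sobolev \cite{Bon,CT,RST,Yao}.

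Nothing of this kind is available in turbulence. Eyink and Aluie \cite{EA} proved that, for continuous fields, the subscale electromotive force around a fixed rectifiable loop tends to zero with the filter scale. This is an instantaneous statement. A loop advected by a H\"older field need not remain rectifiable, and they list this among the ways in which Alfv\'en's theorem may break down. Theories of fast turbulent reconnection \cite{LV,E15} attribute the failure of flux freezing to the roughness of the fields. On the other hand, in simulations of braided fields without null points the relaxation stops short of the Taylor state \cite{YHW}. Yeates and Hornig \cite{YH} described the topology of such fields, in the smooth case, by the integrals of the vector potential along field lines.

\subsection{Symplectic rigidity}

Mollifying a solution gives smooth fields with $B_\ell\cdot E_\ell\to0$. For $L^3$ solutions the convergence takes place in $L^1$, which is what helicity conservation requires. For continuous solutions it is uniform. Field lines form a Hamiltonian system, and $B\cdot E$ acts as the Hamiltonian which deforms that system in time. Symplectic topology separates the two modes of convergence. The $L^p$ norms of a Hamiltonian, $p<\infty$, control only the Calabi invariant, the analogue of helicity \cite{ElP}. The uniform norm also controls which sets can be displaced \cite{LM}. We use this second fact.

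Several ingredients have precedents. Our phase space is Littlejohn's guiding centre phase space \cite{Lit}, with two further coordinates which record flux. Proposition \ref{p:bracket} is a version of the Poisson bracket and interlinking estimates of Buhovsky, Entov and Polterovich \cite{BEP,EnP}. We prove it directly in the form we need, borrowing from \cite{Pol} the comparison of the flows of two cohomologous closed forms. Lemma \ref{l:duality} is a duality in the spirit of \cite{Sul,BEP}. The closest rigidity results concern $C^0$-commuting Hamiltonians \cite{CV} and characteristics under symplectic homeomorphisms \cite{Ops,HLS}. In contrast with the latter, the symplectic maps that we use need not converge.

\subsection{Main results}

We use the following terminology. Periodic fields are regarded as fields on $\R^3$, and curves are drawn in $\R^3$.

\begin{itemize}
\item {\bf Evolutions:} A \emph{continuous ideal evolution} is a pair $B,E\in C(\T^3\times[0,T];\R^3)$ satisfying \eqref{e:Faraday} and \eqref{e:EB}. It is \emph{without null points} if $B\ne0$ everywhere.
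\item {\bf Potential:} We fix a continuous $A_0$ on $\R^3$ with $\curl A_0=B(\cdot,0)$, periodic if $B$ has mean zero. We put $A(\cdot,t)=A_0-\int_0^tE\,ds$, so that $\curl A=B$.
\item {\bf Field lines:} A field line of $B(\cdot,t)$ is a $C^1$ curve $\gamma$ on a compact interval, possibly reduced to a point, whose velocity is a positive multiple of $B$. Its length is $|\gamma|$.
\item {\bf Velocities:} A \emph{field line velocity} is a continuous $v$ with $E=B\times v$. Examples are the fluid velocity $u$ in \eqref{e:MHD} and, away from null points, $E\times B/|B|^2$. A \emph{trajectory} is any solution of $\dot x=v(x,t)$.
\item {\bf Frozen lines:} Let $\gamma$ be a field line of $B(\cdot,0)$ and $\gamma'$ one of $B(\cdot,t)$. We say that $\gamma$ is \emph{carried by $v$ to} $\gamma'$ if there are trajectories $x(\cdot)$, $y(\cdot)$ such that $\gamma$ runs from $x(0)$ to $y(0)$, $\gamma'$ runs from $x(t)$ to $y(t)$, and
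\begin{equation}\label{e:flux}
\int_{\gamma'}A(\cdot,t)\cdot dx-\int_\gamma A_0\cdot dx=\int_0^t\bigl(A(y,s)\cdot\dot y-A(x,s)\cdot\dot x\bigr)\,ds .
\end{equation}
\item {\bf Subfields:} A \emph{closed subfield} of $B(\cdot,t)$ is a finite measure $\mu\ge0$ on $\T^3$ with $\Div(\mu B)=0$. Its \emph{flux} is $\int B\,d\mu\in\R^3$. If $B$ has mean zero, its \emph{helicity} is $\int A\cdot B\,d\mu$. Magnetically closed volumes, magnetic surfaces and closed field lines give examples.
\end{itemize}

Identity \eqref{e:flux} says that no electromagnetic flux passes through the space-time loop formed by the four curves. For smooth solutions it is Alfv\'en's theorem. Our first result extends it to continuous ones.

\begin{theorem}\label{t:main}
Let $(B,E)$ be a continuous ideal evolution without null points, let $u$ be a field line velocity and let $\delta>0$. There exist a field line velocity $v$ with $|v-u|<\delta$ and a constant $C$ such that the following holds for every $t\in[0,T]$.
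\begin{enumerate}[\rm(i)]
\item If $B(\cdot,0)$ is Lipschitz, then every field line $\gamma$ of $B(\cdot,0)$ is carried by $v$ to a field line of $B(\cdot,t)$ of length at most $C|\gamma|$.
\item In general, for every $x\in\R^3$ and $L>0$, the same is true of at least one field line $\gamma$ which starts at $x$ and has $L\le|\gamma|\le CL$.
\end{enumerate}
\end{theorem}

The difference $v-u$ is a slip along the field, and one can take $v=u$ when $B_3>0$ (Remark \ref{r:guide}). Neither trajectories nor field lines are unique at this regularity. Accordingly, the theorem says that the original connections persist; it does not exclude additional ones while the field is rough. The proof is given in Section \ref{s:main}, where we establish a local statement which needs continuity and $B\neq0$ only in the region swept out by the field line.

There are three consequences. The first concerns line-tied fields in the slab $\T^2\times[0,1]$.

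\begin{corollary}\label{c:tied}
Let $B,E$ be continuous on $\T^2\times[0,1]\times[0,T]$ and satisfy \eqref{e:Faraday}--\eqref{e:EB} in the interior. Suppose that $B\neq0$ everywhere, that $E=0$ and $B_3>0$ on the plates $x_3\in\{0,1\}$, and that $B(\cdot,0)$ is Lipschitz. If a field line of $B(\cdot,0)$ joins a point $x$ of the lower plate to a point $y$ of the upper plate, then for every $t$ a field line of $B(\cdot,t)$ joins $x$ to $y$, with the same value of $\int A\cdot dx$. In particular, whenever $B(\cdot,t)$ is Lipschitz, its field line mapping is that of $B(\cdot,0)$.
\end{corollary}

The second concerns the subhelicities which Taylor's theory discards.

\begin{corollary}\label{c:sub}
In the setting of Theorem \ref{t:main}{\rm(i)}, let $\mu$ be a closed subfield of $B(\cdot,0)$. For every $t$ there is a closed subfield $\mu_t$ of $B(\cdot,t)$ with the same flux and, if $B$ has mean zero, the same helicity. It is supported in the set reached at time $t$ by trajectories of $v$ from $\supp\mu$, and $\mu_t(\T^3)\le C\mu(\T^3)$.
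\end{corollary}

The measure $\mu_t$ may be singular even if $\mu$ is not. For $B$ of mean zero, the pairs (flux, helicity) of all closed subfields form a convex cone $\mathcal C(t)\subset\R^4$. Corollary \ref{c:sub} gives $\mathcal C(t)\supset\mathcal C(0)$. By time reversal, $\mathcal C(t)=\mathcal C(0)$ whenever $B(\cdot,t)$ is Lipschitz.

This amounts to infinitely many conservation laws. To see it, let $\xi:\T\to\R^2$ parametrise a smooth simple closed curve clockwise, with $\xi'\neq0$, and set
\begin{equation}\label{e:shear}
A_0=(\xi_1(x_3),\xi_2(x_3),0),\qquad B_0=(-\xi_2'(x_3),\xi_1'(x_3),0).
\end{equation}
The helicity of $B_0$ is $8\pi^2$ times the enclosed area. Each plane $x_3=s$ carries a closed subfield, and $B_0$ on that plane is an outer normal to the curve at $\xi(s)$. If the curve is convex, it follows that $\int(A_0-k)\cdot B_0\,d\mu\ge0$ for all closed subfields $\mu$ if and only if $(k_1,k_2)$ lies in the enclosed region. Hence two such fields with convex curves can be joined by a continuous ideal evolution without null points only if the curves are translates of each other. Helicity records only their area.

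The third consequence is an obstruction to relaxation. For $\mathcal H>0$ the Taylor states on $\T^3$ are the solutions of $\curl B=B$. They are the cases of equality in $\int|B|^2\ge\mathcal H(B)$.

\begin{corollary}\label{c:Taylor}
Let $(B,E)$ be a continuous ideal evolution without null points. Suppose that $B(\cdot,0)$ is Lipschitz, has mean zero, and has a closed subfield of zero flux and negative helicity. Then at every time
\begin{equation}\label{e:far}
\|B-\Lambda\curl^{-1}B\|_{L^\infty(\T^3)}\ge\min_{\T^3}|B|\qquad\text{for all }\Lambda\ge0 .
\end{equation}
If the evolution exists for all $t\ge0$, with $\inf|B|>0$ and $\sup_t\|B(\cdot,t)\|_{C^\alpha}<\infty$ for some $\alpha>0$, then
\[
\inf_{t\ge0}\Bigl(\int_{\T^3}|B|^2\,dx-\mathcal H(B)\Bigr)>0 .
\]
There are smooth, nowhere vanishing data with $\mathcal H>0$ which satisfy the hypothesis.
\end{corollary}

So a solution with such data cannot reach a Taylor state unless it develops a discontinuity or a null point. These results apply in particular to uniform limits of resistive solutions. Our second theorem is a quantitative version for positive resistivity $\eta$. It holds for any velocity field, so arbitrary stirring is allowed.

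\begin{theorem}\label{t:resistive}
Let $0<\alpha<1$, $M\ge1$, $h\in C^\infty(\T)$ and $0<\delta<\max h$. There exist $c,\eta_0>0$ with the following property. Let $0<\eta<\eta_0$, and let $u,B\in C(\T^3\times[0,T];\R^3)$ solve
\[
\partial_tB+\curl(B\times u)=\eta\Delta B,\qquad B(\cdot,0)=(h(x_2),0,1),
\]
with $\|u(\cdot,t)\|_{C^\alpha}\le M$, $\|B(\cdot,t)\|_{C^\alpha}\le M$ and $B_3\ge1/M$ for all $t\in[0,T]$. Then
\[
\max_{\T^3}\frac{B_1(\cdot,t)}{B_3(\cdot,t)}\ge\max h-\delta\qquad\text{for }0\le t\le\min\bigl\{T,\;c\,\eta^{-\frac{2\alpha}{1+\alpha}}\bigr\}.
\]
\end{theorem}

For $\alpha=1/3$ this time is $\eta^{-1/2}$, the Sweet--Parker time \cite{Par}. Thus the shear can be removed at a rate independent of $\eta$ only if every uniform H\"older bound, or the lower bound on $B_3$, is lost. The proof is in Section \ref{s:resistive}.

Finally, continuity cannot be weakened to boundedness.

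\begin{proposition}\label{p:sharp}
There are divergence-free $u,B\in L^\infty(\T^3\times[0,1])$, with $B$ weakly continuous in time, such that $\partial_tB+\curl(B\times u)=0$, $B_3\equiv1$, and
\[
B(\cdot,0)=(\sin x_2,0,1),\qquad B(\cdot,1)=(0,\sin x_1,1).
\]
In particular, the conclusions of Theorem \ref{t:main} and Corollary \ref{c:sub} fail.
\end{proposition}

This example solves the induction equation only. Null points must also be excluded for the system \eqref{e:Faraday}--\eqref{e:EB}. Indeed, $B=(-\partial_2\psi,\partial_1\psi,0)$ and $E=(0,0,\partial_t\psi)$ solve it for any smooth $\psi(x_1,x_2,t)$. We do not know whether null points permit reconnection for continuous solutions of the full system \eqref{e:MHD}. The corollaries and Proposition \ref{p:sharp} are proved in Section \ref{s:corollaries}.

\section{Hamiltonian chords}\label{s:chords}

On a symplectic manifold $(W,\omega)$ we define $X_H$ by $i_{X_H}\omega=-dH$, so that
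\begin{equation}\label{e:antisym}
dg(X_f)=-df(X_g).
\end{equation}
We write $\D^{2n}(a)$ for the closed ball of radius $\sqrt{a/\pi}$ in $(\R^{2n},\omega_{st})$. The only deep result that we use is the following theorem of Lalonde and McDuff \cite[Theorem 1.1]{LM}. It is important that it holds on every symplectic manifold, compact or not.

\begin{LM}
Let $(W,\omega)$ be a symplectic manifold of dimension $2n$, and let $H\in C_c^\infty(W\times[0,1])$. If the time-one map of $H$ displaces a symplectically embedded copy of $\D^{2n}(a)$ from itself, then $\sup H-\inf H\ge a/2$.
\end{LM}

\subsection{A lower bound for a Poisson bracket}

In the box below, the flow of the coordinate $\sigma$ runs from $z=0$ to $z=L$. The proposition says that a function $g$ which resembles $\sigma$ in size only, with no control on derivatives, still moves points across any function $f$ which separates the two ends.

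\begin{proposition}\label{p:bracket}
Let $(W,\omega)$ be a symplectic manifold of dimension $2n\ge4$. Let $L,m>0$ and $\sigma_0<0<\sigma_1<\sigma_2$, put $S=L(\sigma_2-\sigma_1)$, and let $a\ge8S$. Suppose that a neighbourhood of
\[
P=\D^{2n-2}(a)\times[0,L]\times[\sigma_0,\sigma_2]\ni(w,z,\sigma),
\]
with the form $\omega_{st}+d\sigma\wedge dz$, is symplectically embedded in $W$. Let $f:W\to[0,1]$ and $g:W\to\R$ be smooth functions such that
\begin{enumerate}[\rm(i)]
\item $f=0$ near $P\cap\{z=0\}$ and $f=1$ near $P\cap\{z=L\}$;
\item $g<0$ on $P\cap\{\sigma=\sigma_0\}$ and $g>m$ on $P\cap\{\sigma\ge\sigma_1\}$;
\item $\min_{P\cap\{\sigma=\sigma_2\}}g>m+\max_{P\cap\{\sigma\le\sigma_1\}}g$;
\item the integral curves of $X_f$ starting in $P$ exist on $[0,S]$.
\end{enumerate}
Then $\sup_W df(X_g)>m/S$.
\end{proposition}

\begin{proof}
Suppose that $df(X_g)\le m/S$ on $W$. We displace a large ball, in a covering space of an open subset of $W$, by a Hamiltonian of small oscillation. Write $\D=\D^{2n-2}(a)$.

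\smallskip
\emph{Step 1: an annulus.} Choose $0<\delta<|\sigma_0|$ so that $f=0$ near $P\cap\{z\le3\delta\}$, $f=1$ near $P\cap\{z\ge L-3\delta\}$, and $g<0$ on $P\cap\{\sigma\le\sigma_0+\delta\}$. For $0<\delta'\ll\delta$ let $\Gamma_0$ and $\Gamma_1$ be the smooth convex curves obtained by rounding, at scale $\delta'$, the corners of the rectangles
\[
[\delta+\delta',L-\delta-\delta']\times[\sigma_0+\delta',\sigma_1]\quad\text{and}\quad[\delta,L-\delta]\times[\sigma_0,\sigma_2].
\]
They bound a closed annulus $R$ of area $\tau_0=(L-2\delta)(\sigma_2-\sigma_1)+O(\delta')<S$. Foliate $R$ by curves which are star-shaped about $(L/2,0)$. Let $(k,\tau)\in\R/\Z\times[0,\tau_0]$ be action-angle coordinates for this foliation, so that
\[
d\sigma\wedge dz=d\tau\wedge dk,\qquad \Gamma_0=\{\tau=0\},\qquad\Gamma_1=\{\tau=\tau_0\}.
\]
We normalise $k$ so that $\{k=0\}$ is the left-hand segment of $R\cap\{\sigma=0\}$. The angle $k$ increases clockwise, that is, with $z$ along the upper side, and $X_k=-\partial_\tau$. Every point of $U=\D\times R$ is of at least one of three types:
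\begin{enumerate}[(a)]
\item $z\le3\delta$ or $z\ge L-3\delta$, and $f$ is identically $0$ or $1$ nearby;
\item $\sigma\le\sigma_0+\delta$, and $g<0$;
\item $\sigma\ge\sigma_1$, and $g>m$.
\end{enumerate}

\smallskip
\emph{Step 2: a circle-valued function.} Let
\[
W'=W\setminus\bigl(\{g=0\}\cap\overline{\{0<f<1\}}\bigr).
\]
This is an open set containing $U$. Define $F:W'\to\R/\Z$ by $F=f \bmod 1$ on $\{g>0\}$ and $F=0$ on $\{g\le0\}$. Near a point of $W'\cap\{g=0\}$ we have $f\in\{0,1\}$, so $F$ is smooth.

Cut $U$ along $\{k=0\}$. On the cut set, $F$ has the continuous lift which equals $f$ where $\sigma\ge0$ and $1$ where $\sigma\le0$. This lift and the lift of $k$ both take values in $[0,1]$. Both equal $0$ on the upper edge of the cut and $1$ on the lower edge. Hence $F-k$ has a smooth real lift $H$ on $U$, with $|H|\le1$.

\smallskip
\emph{Step 3: displacement.} Let $\phi^\tau$ be the flow of $X_F$ on $W'$. Points of type (a) or (b) are fixed. A point of type (c) follows $X_f$ as long as $g>0$. By \eqref{e:antisym}, $g$ decreases along its path by at most $\tau_0m/S<m$ up to time $\tau_0$, so the path stays in $\{g>0\}$. Thus $\phi^\tau$ is defined for $0\le\tau\le\tau_0$ on $U$, and therefore on a neighbourhood of $U$. Extend $H$ to a function with compact support in this neighbourhood, so that $|H|\le2$ and $H$ lifts $F-k$ near $U$. Put $H_\tau=H\circ(\phi^\tau)^{-1}$, extended by zero to $W'$.

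For $(w,k,0)\in\D\times\Gamma_0$ the curve $c(\tau)=\phi^\tau(w,k,\tau)$ satisfies
\[
\dot c=D\phi^\tau(X_F+\partial_\tau)=D\phi^\tau(X_H)=X_{H_\tau}(c).
\]
So the time-$\tau_0$ map of $H_\tau$ sends $\D\times\Gamma_0$ to $\phi^{\tau_0}(\D\times\Gamma_1)$. These two sets are disjoint. Indeed, the points of $\D\times\Gamma_1$ of type (a) or (b) have not moved. The others start on $\{\sigma=\sigma_2\}$, and by (iii) they end at a value of $g$ larger than any taken on $\D\times\Gamma_0$. By compactness, $U_0=U\cap\{\tau\le\tau'\}$ is also displaced from itself, for some $\tau'>0$.

\smallskip
\emph{Step 4: a covering.} Choose an integer $N>a/\tau'$, and consider the $N$-fold covering
\[
W_N=\{(q,s)\in W'\times\R/N\Z:\ s=F(q)\bmod1\}.
\]
The lift of $H_\tau$ to $W_N$ has compact support and displaces the preimage of $U_0$. Since $F-k$ has a real lift, this preimage is $\D\times(\R/N\Z)\times[0,\tau']$. It contains the product of $\D$ with a rectangle of area larger than $a$, hence a symplectic copy of $\D^{2n}(a)$. After rescaling time, the energy-capacity inequality gives $a/2\le4\tau_0<4S$. This contradicts $a\ge8S$.
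\end{proof}

\subsection{Slowly increasing functions}

The function $f$ will come from the next lemma. Integral curves of duration zero are allowed.

\begin{lemma}\label{l:duality}
Let $V$ be a bounded, uniformly continuous vector field on $\R^d$. Let $K_0,K_1\subset K$ be non-empty compact sets, and let $L'>0$. Suppose that no integral curve of $V$ in $K$, of duration at most $L'$, runs from $K_0$ to $K_1$. Then there is a smooth $f:\R^d\to[0,1]$ with $f=0$ near $K_0$, $f=1$ near $K_1$, and $V\cdot\nabla f<1/L'$ on $K$.
\end{lemma}

\begin{proof}
For $N\ge1$ put
\[
d_N(q)=\inf\int_0^s\bigl(1+N|\dot c-V(c)|+N\dist(c,K)\bigr)\,dr,
\]
where the infimum is over all $s\ge0$ and all Lipschitz curves $c:[0,s]\to\R^d$ from $K_0$ to $q$. Then $d_N=0$ on $K_0$. Appending a segment traversed very quickly shows that $d_N$ is $N$-Lipschitz. Appending a short piece of $r\mapsto q+rV(q)$ shows that
\begin{equation}\label{e:HJ}
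V\cdot\nabla d_N\le1+N\dist(\cdot,K)\quad\text{a.e.}
\end{equation}

We claim that $L'':=\min_{K_1}d_N>L'$ for some $N$. Otherwise there are curves $c_N$ from $K_0$ to $K_1$, of duration at most $L'+1/N$, such that
\[
c_N(r)=c_N(0)+\int_0^rV(c_N)+O(1/N),\qquad\int\dist(c_N,K)=O(1/N).
\]
A subsequence converges uniformly to an integral curve of the excluded kind.

Fix such an $N$ and a small $\eps>0$. By \eqref{e:HJ} and the uniform continuity of $V$, a sufficiently fine mollification $d$ of $d_N$ satisfies $|d-d_N|<\eps$ and $V\cdot\nabla d\le1+\eps$ on $K$. Take $f=\chi(d)$, where $\chi=0$ on $(-\infty,2\eps]$, $\chi=1$ on $[L''-2\eps,\infty)$ and $0\le\chi'\le(L''-5\eps)^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{The local statement}

Let $Q\subset\R^3\times[0,T]$ be relatively open. Let $A,B,E$ be continuous on $Q$, with $\curl A=B$, $\partial_tA=-E$ and $B\cdot E=0$. Let $\lambda$ be a smooth vector field on $Q$ with $\lambda\cdot B>0$, and let $\lambda_0$ be a smooth function on $Q$. Set
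\begin{equation}\label{e:bv}
b=\frac{B}{\lambda\cdot B},\qquad v=\frac{E\times\lambda+\lambda_0B}{\lambda\cdot B}.
\end{equation}
Then $B\times v=E$, so $v$ is a field line velocity.

\begin{theorem}\label{t:local}
Let $(x_*,0)\in Q$ and $L>0$. Let $\mathcal F$ be the union of all integral curves of $b(\cdot,0)$ which start at $x_*$ and have duration at most $L$. Suppose that a compact set $\mathcal K\subset Q$ contains the graph of every trajectory of $v$ which starts in $\mathcal F$ at time $0$, and put
\[
M=1+\max_{\mathcal K}\frac{|E\cdot\curl\lambda-B\cdot(\partial_t\lambda+\nabla\lambda_0)|}{\lambda\cdot B}.
\]
Then some integral curve $\gamma:[0,L]\to\R^3$ of $b(\cdot,0)$ with $\gamma(0)=x_*$ is carried by $v$ to an integral curve $\gamma'$ of $b(\cdot,T)$ of duration at most $L'=18e^{3MT}L$. Moreover, $\gamma'$ lies in the set reached at time $T$ by trajectories of $v$ from $\mathcal F$.
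\end{theorem}

\subsection{The phase space}\label{s:phase}

In this subsection the fields are smooth in $x$, and we do not assume that $B\cdot E=0$. With $t$ as a parameter, consider on $\R^6\ni(x,\vartheta,\rho,\sigma)$ the forms
\[
\Theta_t=\rho\,(A\cdot dx-d\vartheta)+\sigma\,\lambda\cdot dx,\qquad\omega_t=d\Theta_t,
\]
and put
\[
B^*=\rho B+\sigma\curl\lambda,\qquad E^*=\rho E-\sigma(\partial_t\lambda+\nabla\lambda_0).
\]
For a vector $V=(\dot x,\dot\vartheta,\dot\rho,\dot\sigma)$ we have
\begin{equation}\label{e:contraction}
i_V\omega_t=(B^*\times\dot x+\dot\sigma\lambda+\dot\rho A)\cdot dx-\dot\rho\,d\vartheta+(\dot\vartheta-A\cdot\dot x)\,d\rho-(\lambda\cdot\dot x)\,d\sigma .
\end{equation}

\begin{lemma}\label{l:phase}
On the set where $\lambda\cdot B^*>0$ the following hold.
\begin{enumerate}[\rm(i)]
\item The form $\omega_t$ is symplectic, and $|X_f|\le C|\nabla f|$. The constant depends only on upper bounds for $|A|$, $|B^*|$, $|\lambda|$ and $1/(\lambda\cdot B^*)$.
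\item The Hamiltonian vector field of $\sigma$ is
\begin{equation}\label{e:Xsigma}
X_\sigma=\frac{1}{\lambda\cdot B^*}\,(B^*,\,A\cdot B^*,\,0,\,0).
\end{equation}
\item The flow $\Psi_t$ of the time-dependent vector field $V$ given by
\begin{equation}\label{e:V}
\dot x=\frac{E^*\times\lambda+\lambda_0B^*}{\lambda\cdot B^*},\qquad\dot\vartheta=A\cdot\dot x,\qquad\dot\rho=0,\qquad\dot\sigma=\frac{E^*\cdot B^*}{\lambda\cdot B^*}
\end{equation}
satisfies $\Psi_t^*\omega_t=\omega_0$ wherever it is defined.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:contraction}, the form $i_V\omega_t$ determines $\dot\rho$, $\lambda\cdot\dot x$ and $Z=B^*\times\dot x+\dot\sigma\lambda$. From these,
\[
\dot\sigma=\frac{Z\cdot B^*}{\lambda\cdot B^*},\qquad\dot x=\frac{Z\times\lambda+(\lambda\cdot\dot x)B^*}{\lambda\cdot B^*},
\]
and then $\dot\vartheta$ is determined too. This proves (i) and (ii). For the field \eqref{e:V} we get $i_V\omega_t=E^*\cdot dx-\lambda_0\,d\sigma$. Hence $\partial_t\Theta_t+i_V\omega_t=-d(\sigma\lambda_0)$, and
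\[
\frac{d}{dt}\Psi_t^*\omega_t=\Psi_t^*d(\partial_t\Theta_t+i_V\omega_t)=0 .\qedhere
\]
\end{proof}

No derivative of $B$ or $E$ appears in \eqref{e:Xsigma} or \eqref{e:V}. This is why the construction survives uniform limits.

\subsection{Proof of Theorem \ref{t:local}}

After a rigid motion we may assume that $x_*=0$ and $B_3(0,0)>0$. On $\R^4\ni(x,\vartheta)$ consider the lifted fields
\[
\hat b=(b,A\cdot b),\qquad\hat v=(v,A\cdot v).
\]
Let $\hat{\mathcal F}$ be the union of the integral curves $[0,L]\to\R^4$ of $\hat b(\cdot,0)$ which start at the origin, and let $\hat{\mathcal F}_1$ be the set of their endpoints. Let $K$, $K_0$ and $K_1$ be the sets reached at time $T$ by trajectories of $\hat v$ from $\hat{\mathcal F}$, from the origin and from $\hat{\mathcal F}_1$, respectively. All these sets are compact by the Arzel\`a--Ascoli theorem. It suffices to find an integral curve of $\hat b(\cdot,T)$ in $K$, of duration at most $L'$, from $K_0$ to $K_1$. Indeed, the equality of the $\vartheta$-coordinates at its endpoint is exactly \eqref{e:flux}.

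\smallskip
\emph{Step 1: reductions.} Suppose that an integral curve of $\hat b(\cdot,0)$ from the origin returns to the origin at a time $s\in(0,L]$. Then the theorem for $L$ follows from the theorem for $L-s$ by prepending this loop to $\gamma$; for $s=L$ it is trivial. Since $B_3(0,0)>0$, such return times are bounded from below. After finitely many reductions we may therefore assume that
\begin{equation}\label{e:noreturn}
\text{no integral curve of $\hat b(\cdot,0)$ from the origin returns to it at a time in }(0,L].
\end{equation}

Now suppose that the required curve does not exist. Apply Lemma \ref{l:duality} to a compactly supported continuous field which equals $\hat b(\cdot,T)$ near $K$. We obtain a smooth function $f=f(x,\vartheta)$ with values in $[0,1]$ such that
\begin{equation}\label{e:f}
f=0\text{ near }K_0,\qquad f=1\text{ near }K_1,\qquad\hat b(\cdot,T)\cdot\nabla f<1/L'\text{ on }K.
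\end{equation}
This function is fixed for the rest of the proof.

\smallskip
\emph{Step 2: mollification.} Mollify $A,B,E$ in $x$ at scale $\ell$, and apply Section \ref{s:phase} to $A_\ell,B_\ell,E_\ell$. We obtain $\omega^\ell_t$, $X_\sigma^\ell$, $V^\ell$ and $\Psi^\ell_t$. We work on the set $\mathcal N$ where $(x,t)$ lies in a small neighbourhood of $\mathcal K$ and $(\rho,\sigma)$ lies in a small neighbourhood of $(1,0)$. For small $\ell$, the quantity $\lambda\cdot B_\ell^*$ is bounded from below on $\mathcal N$, uniformly in $\ell$. Furthermore,
\[
\kappa=\kappa_\ell:=\ell+\sup_{\mathcal N}\frac{\rho^2|E_\ell\cdot B_\ell|}{\lambda\cdot B_\ell^*}\longrightarrow0\quad\text{as }\ell\to0 .
\]
This is where \eqref{e:EB} enters. Expanding $E^*\cdot B^*$ in \eqref{e:V} and using the definition of $M$, we see that, for $\mathcal N$ and $\ell$ small enough,
\begin{equation}\label{e:sigmadot}
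|\dot\sigma|\le M(|\sigma|+\kappa)\quad\text{along }V^\ell\text{ in }\mathcal N.
\end{equation}

The fields $X_\sigma^\ell$ and $V^\ell$ converge uniformly on $\mathcal N$ to the continuous fields given by \eqref{e:Xsigma} and \eqref{e:V} without mollification. For the limit fields $\dot\rho=0$ and $|\dot\sigma|\le M|\sigma|$. So their integral curves cannot leave the set $\{\rho=1,\sigma=0\}$, on which the fields equal $\hat b$ and $\hat v$. We identify this set with $\R^4$.

We now appeal to the convergence theorem for ordinary differential equations without uniqueness \cite[Chapter II, Theorem 3.2]{Har}. It shows that integral curves of $X_\sigma^\ell$ at $t=0$, whose initial points tend to the origin of $\R^4$, exist on $[0,L]$ for small $\ell$. Along subsequences they converge uniformly to integral curves of $\hat b(\cdot,0)$. In the same way, trajectories of $V^\ell$ whose initial points tend to $\hat{\mathcal F}$ remain in $\mathcal N$ up to time $T$, and subconverge to trajectories of $\hat v$.

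Put $C=e^{MT}$, and choose the parameters
\[
\eps=2C\kappa,\quad\sigma_0=-\eps,\quad\sigma_1=\eps,\quad\sigma_2=6C^2\eps,\quad m=\frac{\eps}{3C},\quad a=\sqrt\eps .
\]
With $S=L(\sigma_2-\sigma_1)$ we have $a\ge8S$ for small $\ell$, and
\begin{equation}\label{e:mS}
\frac mS>\frac1{18C^3L}=\frac1{L'}.
\end{equation}

\smallskip
\emph{Step 3: a box at time $0$.} Let $\Sigma$ be the hypersurface $\{x_3=0\}$ of $\R^6$, near the point $q_*$ with $(x,\vartheta,\rho,\sigma)=(0,0,1,0)$. For a vector field $Y$ put
\[
k_Y(x_1,x_2)=\int_0^{x_2}Y_2(0,s,0)\,ds+\int_0^{x_1}Y_1(s,x_2,0)\,ds .
\]
On the plane $x_3=0$ we then have $Y\cdot dx=dk_Y+\bigl(\int_0^{x_1}(\curl Y)_3\,ds\bigr)dx_2$. Apply this to $A_\ell$ and to $\lambda$ at time $0$, and put $\Pi=\int_0^{x_1}(B_\ell^*)_3\,ds$. This gives
\[
\Theta_0^\ell|_\Sigma=\Pi\,dx_2+\rho\,d(k_{A_\ell}-\vartheta)+\sigma\,dk_\lambda .
\]
With $w=(\Pi,\,x_2,\,\rho-1,\,k_{A_\ell}-\vartheta)$ it follows that
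\[
\omega_0^\ell|_\Sigma=dw_1\wedge dw_2+dw_3\wedge dw_4+d\sigma\wedge dk_\lambda .
\]
Near $q_*$ the derivative $\partial_1\Pi=(B^*_\ell)_3$ is bounded from below, and $A_\ell$ is bounded, both uniformly in $\ell$. Hence $(w,\sigma)$ is a chart on $\Sigma$ whose image contains a fixed neighbourhood of $0$. Its inverse $q_\ell(w,\sigma)$ satisfies $|q_\ell-q_*|\le C'(|w|+|\sigma|)$, with $C'$ independent of $\ell$.

Let $\varphi_\ell^s$ be the flow of $X_\sigma^\ell$ at $t=0$. The map $(q,s)\mapsto\varphi_\ell^s(q)$ pulls $\omega_0^\ell$ back to $\omega_0^\ell|_\Sigma+d\sigma\wedge ds$. Therefore
\[
\iota_\ell(w,z,\sigma)=\varphi_\ell^{\,z-k_\lambda(q)}(q),\qquad q=q_\ell(w,\sigma),
\]
pulls $\omega^\ell_0$ back to $\omega_{st}+d\sigma\wedge dz$, and it preserves the coordinate $\sigma$. Let
\[
P_\ell=\D^4(a)\times[0,L]\times[\sigma_0,\sigma_2].
\]
On $P_\ell$ we have $q\to q_*$ and $k_\lambda(q)\to0$ uniformly as $\ell\to0$. By Step 2, $\iota_\ell$ is defined near $P_\ell$ for small $\ell$. The limit points of $\iota_\ell(P_\ell)$ lie in $\hat{\mathcal F}$. Those of the face $z=0$ lie at the origin, and those of the face $z=L$ lie in $\hat{\mathcal F}_1$.

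The map $\iota_\ell$ is injective on $P_\ell$ for small $\ell$. Otherwise, along a sequence $\ell\to0$, we would have $\varphi_\ell^s(q)=q'$ with $q,q'\in\Sigma$ tending to $q_*$ and $0<s\le L+o(1)$. Since $\dot x_3$ is bounded from below near $q_*$, these times $s$ stay away from $0$. In the limit we contradict \eqref{e:noreturn}. Being an injective local diffeomorphism on a compact set, $\iota_\ell$ embeds a neighbourhood of $P_\ell$.

\smallskip
\emph{Step 4: the box at time $T$.} By \eqref{e:Xsigma} and \eqref{e:f} there is an open neighbourhood $W$ of $K$ in $\R^6$, independent of $\ell$, with the following property. For all small $\ell$, the form $\omega_T^\ell$ is symplectic on $W$, the field $X_f$ is bounded on $W$ uniformly in $\ell$, and
\begin{equation}\label{e:slow}
df(X_\sigma^\ell)\le1/L'\quad\text{on }W.
\end{equation}
By Lemma \ref{l:phase}(iii) and Step 2, $\Psi^\ell_T\circ\iota_\ell$ embeds a neighbourhood of $P_\ell$ symplectically in $(W,\omega_T^\ell)$. We check the hypotheses of Proposition \ref{p:bracket} for this embedding, with $g$ the coordinate function $\sigma$ on $W$.

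As $\ell\to0$, the image of $P_\ell$ approaches $K$, and the images of the faces $z=0$ and $z=L$ approach $K_0$ and $K_1$. So (i) follows from \eqref{e:f}. Condition (iv) holds because $X_f$ is uniformly bounded and $S\to0$.

By \eqref{e:sigmadot}, along each trajectory of $V^\ell$ from the box,
\[
C^{-1}(|\sigma(0)|+\kappa)\le|\sigma(t)|+\kappa\le C(|\sigma(0)|+\kappa),\qquad0\le t\le T.
\]
If $|\sigma(0)|\ge\eps=2C\kappa$, then $|\sigma(t)|\ge|\sigma(0)|/(2C)$ for all $t$, so $\sigma$ keeps its sign. If $|\sigma(0)|\le\eps$, then $|\sigma(T)|\le2C\eps$. Thus, on the embedded box,
\begin{align*}
g&<0&&\text{where }\sigma=\sigma_0, & g&\ge\eps/(2C)>m&&\text{where }\sigma\ge\sigma_1,\\
g&\le2C\eps&&\text{where }\sigma\le\sigma_1, & g&\ge3C\eps>m+2C\eps&&\text{where }\sigma=\sigma_2 .
\end{align*}
This gives (ii) and (iii). Proposition \ref{p:bracket} and \eqref{e:mS} now yield $\sup_Wdf(X_\sigma^\ell)>1/L'$, which contradicts \eqref{e:slow}. The proof of Theorem \ref{t:local} is complete.\qed

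\subsection{Conclusion}\label{s:conclusion}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take for $\lambda$ a smooth periodic field so close to $B$ that $\lambda\cdot B>0$. Since $E=B\times u$, formula \eqref{e:bv} becomes
\[
v=u+(\lambda_0-\lambda\cdot u)\,b .
\]
Choose a smooth periodic $\lambda_0$ so close to $\lambda\cdot u$ that $|v-u|<\delta$. The fields $b$ and $v$ are bounded, so Theorem \ref{t:local} applies on $Q=\R^3\times[0,t]$, for every $x_*$ and $L$. By periodicity the constant $M$ is bounded independently of $x_*$, $L$ and $t$. Since $|b|$ is bounded above and below, the duration of an integral curve of $b$ is comparable to its length. This proves (ii). If $B(\cdot,0)$ is Lipschitz, the integral curve of $b(\cdot,0)$ from $x_*$ is unique, and (i) follows.
\end{proof}

\begin{remark}\label{r:guide}
If $B_3>0$, take $\lambda=e_3$. The duration of $\gamma'$ is then $y_3(t)-x_3(t)\le L+2t\sup|v|$, whatever the derivatives of $\lambda_0$ are. Letting $\lambda_0\to u_3$ uniformly and applying the Arzel\`a--Ascoli theorem, we find that the field lines in Theorem \ref{t:main} are carried by $u$ itself.
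\end{remark}

\section{Proof of Theorem \ref{t:resistive}}\label{s:resistive}

Put $h^*=\max h$. Fix $0<\theta<\min\{1/3,h^*/6\}$ so small that $(1-3\theta)(h^*-6\theta)\ge h^*-\delta$. Fix also an interval $I=[s_*-r,s_*+r]$ on which $h>h^*-\theta$. Mollify in $x$ at the scale $\ell=\eta^{1/(1+\alpha)}$. For $\eta$ small we have $h_\ell\ge h^*-\theta$ on $I$.

The field $B_\ell$ satisfies \eqref{e:Faraday} with $E_\ell=(B\times u)_\ell+\eta\curl B_\ell$. We have the standard estimates $|(B\times u)_\ell-B_\ell\times u_\ell|\le C\ell^{2\alpha}$ and $|\curl B_\ell|\le C\ell^{\alpha-1}$. They give
\[
|E_\ell|\le C,\qquad|E_\ell\cdot B_\ell|\le C\eta^{\frac{2\alpha}{1+\alpha}},
\]
where $C$ depends only on $\alpha$ and $M$.

We use Section \ref{s:phase} with $\lambda=e_3$, $\lambda_0=0$ and $\rho=1$, omitting the coordinates $\vartheta$ and $\rho$. The computation is unchanged. On $W=\R^4\ni(x,\sigma)$ the forms $\omega_t=d(A_\ell\cdot dx+\sigma\,dx_3)$ are symplectic, and $X_\sigma=(B_\ell/B_{\ell,3},0)$. The flow $\Psi_t$ of
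\[
\dot x=\frac{E_\ell\times e_3}{B_{\ell,3}},\qquad\dot\sigma=\frac{E_\ell\cdot B_\ell}{B_{\ell,3}}
\]
satisfies $\Psi_t^*\omega_t=\omega_0$. Put $\sigma_1=\pi\theta r/8$ and $\eps=\theta\sigma_1$. If $c$ is small enough and $t\le c\,\eta^{-2\alpha/(1+\alpha)}$, then $\Psi_t$ changes $\sigma$ by at most $\eps$. Fix such a $t$, and choose $L$ so large that $\Psi_t$ changes $x$ by at most $\theta L$.

At time zero, $\omega_0=dx_1\wedge dx_2+h_\ell(x_2)\,dx_2\wedge dx_3+d\sigma\wedge dx_3$. The diffeomorphism
\[
\iota(y_1,y_2,z,\sigma)=(y_1+z\,h_\ell(y_2),\,y_2,\,z,\,\sigma)
\]
pulls this back to $dy_1\wedge dy_2+d\sigma\wedge dz$. Let $(y_1,y_2)$ range over the ellipse with centre $(0,s_*)$ and semi-axes $\theta L$ and $r$. This is a symplectic copy of $\D^2(a)$ with $a=\pi\theta Lr$. Take
\[
\sigma_0=-2\eps,\qquad\sigma_2=2\sigma_1,\qquad m=\sigma_1-3\eps,
\]
so that $S=L\sigma_1$ and $a=8S$. Embed the box $P$ by $\Psi_t\circ\iota$, and let $g$ be the coordinate $\sigma$ on $W$. Since $g$ differs from the box coordinate $\sigma$ by at most $\eps$, conditions (ii) and (iii) of Proposition \ref{p:bracket} hold.

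On the image of the face $z=0$ we have $x_1\le2\theta L$. On the image of the face $z=L$ we have $x_1\ge(h^*-3\theta)L$. So (i) holds for a function $f=\chi(x_1)$ with $0\le\chi'\le((h^*-6\theta)L)^{-1}$. The field $X_f$ is bounded, which gives (iv). By the proposition, at some point
\[
\chi'(x_1)\,\frac{B_{\ell,1}}{B_{\ell,3}}>\frac mS=\frac{1-3\theta}{L},\qquad\text{hence}\qquad\frac{B_{\ell,1}}{B_{\ell,3}}>h^*-\delta .
\]
Finally, an inequality $B_1\le sB_3$ on $\T^3$ is preserved by mollification. Therefore $\max B_1/B_3\ge\max B_{\ell,1}/B_{\ell,3}$, and the theorem follows.\qed

\section{Proof of Corollaries \ref{c:tied}--\ref{c:Taylor} and Proposition \ref{p:sharp}}\label{s:corollaries}

\begin{proof}[Proof of Corollary \ref{c:tied}]
On the convex set $\R^2\times[0,1]$ the Poincar\'e formula gives a continuous potential $A_0$, and we define $A$ as before. By a partition of unity, choose a smooth $\lambda$, periodic in $(x_1,x_2)$, with $\lambda\cdot B>0$ everywhere and $\lambda=e_3$ near the plates. Let $\lambda_0=0$. Then $v_3=0$ near the plates, and $v=0$ on them.

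Let $\gamma$ be the given field line. For small $\delta>0$ let $\gamma_\delta$ be its part between the heights $\delta$ and $1-\delta$. Since $B_3>0$ near the plates, $\gamma_\delta$ is a single arc in the slab $\delta\le x_3\le1-\delta$. No trajectory of $v$ can leave this slab. Theorem \ref{t:local}, applied on $\R^2\times(0,1)\times[0,t]$, shows that $\gamma_\delta$ is carried to a field line $\gamma_\delta'$ whose duration is bounded independently of $\delta$.

The two trajectories in \eqref{e:flux} stay at the heights $\delta$ and $1-\delta$, where $|v|\to0$ as $\delta\to0$. Hence a subsequence of $\gamma_\delta'$ converges in $C^1$ to a field line from $x$ to $y$, and the right-hand side of \eqref{e:flux} tends to zero. If $B(\cdot,t)$ is Lipschitz, this field line is the only one from $x$. The same argument then applies backwards in time, so the two field line mappings coincide.
\end{proof}

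\begin{proof}[Proof of Corollary \ref{c:sub}]
We treat the case of mean zero; in general one omits the terms containing $A$. Let $\lambda$, $b$ and $v$ be as in Section \ref{s:conclusion}, and write $b_t=b(\cdot,t)$ and $A_t=A(\cdot,t)$. The measure $\nu=(\lambda\cdot B)(\cdot,0)\,\mu$ satisfies $\Div(\nu b_0)=0$. It is therefore invariant under the flow of the Lipschitz field $b_0$. We may assume that $\nu$ has mass one.

Let $\mathcal M$ be the set of measures $\nu'\ge0$ on $\T^3$ which satisfy $\Div(\nu'b_t)=0$, have mass at most $18e^{3MT}$, and are supported in the compact set reached from $\supp\mu$ at time $t$. It is convex and weakly compact. We look for $\nu'\in\mathcal M$ with
\[
\int(b_t,\,A_t\cdot b_t)\,d\nu'=\int(b_0,\,A_0\cdot b_0)\,d\nu ,
\]
for then $\mu_t=\nu'/(\lambda\cdot B)(\cdot,t)$ has the required properties. By the separation theorem in $\R^4$ it suffices to find, for each $(k,c)\in\R^3\times\R$, some $\nu'\in\mathcal M$ with
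\begin{equation}\label{e:sep}
\int(k+cA_t)\cdot b_t\,d\nu'\ge J:=\int(k+cA_0)\cdot b_0\,d\nu .
\end{equation}

By the invariance of $\nu$, for every $L$ there is an integral curve $\gamma_L$ of $b_0$ in $\supp\nu$, of duration $L$, with $\int_{\gamma_L}(k+cA_0)\cdot dx\ge JL$. By Theorem \ref{t:local} it is carried to a curve $\gamma_L'$. The fields $v$ and $A$ are bounded. So the endpoints move by a bounded amount in $\R^3$, and the right-hand side of \eqref{e:flux} is bounded, both independently of $L$. Therefore
\[
\int_{\gamma_L'}(k+cA_t)\cdot dx\ge JL-O(1).
\]
Any weak limit, as $L\to\infty$, of the measures $L^{-1}\int\delta_{\gamma_L'(s)}\,ds$ on $\T^3$ belongs to $\mathcal M$ and satisfies \eqref{e:sep}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Taylor}]
By Corollary \ref{c:sub}, $B(\cdot,t)$ has a closed subfield $\mu_t$ of zero flux and negative helicity. The potentials $A$ and $\curl^{-1}B$ differ by a constant and by the gradient of a periodic $C^1$ function. Neither term contributes to the helicity of $\mu_t$. So $\curl^{-1}B\cdot B<0$ at some point. At that point $|B-\Lambda\curl^{-1}B|\ge|B|$, which proves \eqref{e:far}.

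Next expand $B=\sum_\beta B^\beta$ in eigenfields of $\curl$, with eigenvalues $\beta$, $|\beta|\ge1$. Since $0\le1-\beta^{-1}\le2$,
\[
\int|B|^2\,dx-\mathcal H(B)=\sum_\beta(1-\beta^{-1})\|B^\beta\|_{L^2}^2\ge\tfrac12\|B-\curl^{-1}B\|_{L^2}^2 .
\]
Under the additional assumptions, $B-\curl^{-1}B$ is uniformly bounded in $C^\alpha$. By \eqref{e:far} its supremum is bounded from below, and hence so is its $L^2$ norm.

For an example, take \eqref{e:shear} with $\xi$ the boundary of a smooth U-shaped region. The helicity is positive. On the two inner walls of the U there are points $\xi(s_1)$ and $\xi(s_2)$ which face each other. Their outer normals are $n$ and $-n$, with $(\xi(s_1)-\xi(s_2))\cdot n<0$. Let $\mu$ be the sum of the area measures on the planes $x_3=s_i$, with weights $|\xi'(s_i)|^{-1}$. This is a closed subfield of zero flux, and its helicity is $4\pi^2(\xi(s_1)-\xi(s_2))\cdot n<0$.
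\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sharp}]
We use the square rotation of Depauw \cite{Dep}. On $[0,\pi]^2$ put
\[
r=\max\{|x_1-\tfrac\pi2|,|x_2-\tfrac\pi2|\},\qquad w=(-\partial_2r^2,\partial_1r^2).
\]
The flow $Y_t$ of $w$ moves each square $\{r=\text{const}\}$ along itself with speed $2r$. The maps $Y_t$ and $Y_t^{-1}$ are Lipschitz, jointly in space and time, and $Y_1$ is the rotation by $\pi/2$ about the centre. Define $\psi$ by $\psi(Y_t(x_1,x_2),t)=\cos x_2$. Then $\psi(\cdot,1)=-\cos x_1$.

Extend $\psi$ and $w$ to $\T^2$ by reflection in the lines $x_i\in\pi\Z$. The extension of $\psi$ is Lipschitz. The extension of $w$ is bounded, and it is divergence-free because $w$ is tangent to these lines. Moreover $\partial_t\psi+w\cdot\nabla\psi=0$ almost everywhere. Put
\[
u=(w,0),\qquad B=(-\partial_2\psi,\partial_1\psi,1).
\]
Then $B\times u=(-w_2,w_1,\partial_t\psi)$, whose curl is $(\partial_2\partial_t\psi,-\partial_1\partial_t\psi,\Div w)=-\partial_tB$. The initial and final values of $B$ are as stated.

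The field lines of $B(\cdot,0)$ in the plane $x_2=\pi/2$ have direction $(1,0,1)$, whereas $x_1$ is constant along every field line of $B(\cdot,1)$. So no bounded velocity carries a long field line of the first kind to one of the second. Likewise, the flux of the subfield on that plane has a non-zero first component, which is impossible at time $1$.
\end{proof}

\end{document}
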